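# The large charge limit of the SU(2) monopole moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract**: The moduli spaces of SU(2) monopoles on $\mathbb R^3$, with rescaled $L^2$ metrics, are shown to converge as the charge tends to infinity. The limit is the space of probability measures with Newtonian potential at most 1, equipped with an explicit transport metric. Magnetic bags are points of this space. The convergence includes the monopoles whose cores overlap.

## 1. Introduction

Bolognesi [Bo] proposed that monopoles of large charge $N$ can look like magnetic bags, and that the infinite dimensional family of bag shapes reflects the $4N$ dimensional moduli space. The proposal was developed in [LW], [M2], [Ha] and [HPS]. Taubes [T] constructed solutions that are nearly spherical bags. Sun and Wang [SW] have since realized every bag made of finitely many nested smooth surfaces with nonnegative charge. These theorems produce particular sequences of monopoles. This paper finds the limit of the moduli spaces themselves, as metric spaces.

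The metric in question is the $L^2$ metric, whose geodesics model slow motion [M1]. It is known in closed form for $N\le 2$ [AH]. Its asymptotics for fixed $N$ and large separation are studied in [GM], [Bi1], [KS] and [FKS]. Those results do not reach the regime of bags, where $N$ is unbounded and the cores can merge.

Parts 1–3 below define the spaces, and Part 4 states the theorems.

*Part 1*: A monopole is a connection $A$ and an $\mathfrak{su}(2)$ valued function $\Phi$ on $\mathbb R^3$ with

$$*F_A=\nabla_A\Phi\quad\text{and}\quad \lim_{|x|\to\infty}|\Phi|=1,\tag{1.1}$$

where $|a|^2=-2\,\mathrm{tr}(a^2)$. Then $|\Phi|\le1$ and $|\Phi|=1-N/|x|+O(|x|^{-2})$, the integer $N$ being the charge [JT]. Let $\mathcal M_N$ be the moduli space of framed monopoles of charge $N$. A tangent vector is a square integrable solution $\xi=(a,\eta)$ of the linearized equations that is orthogonal to the gauge orbit. Its squared length is $\frac1{4\pi}\int|\xi|^2$. This makes $\mathcal M_N$ a connected, complete hyperkähler manifold of dimension $4N$ [AH].

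Let $d_N$ be $N^{-3/2}$ times the Riemannian distance. With this normalization, a translation through distance $N$, the radius of the spherical bag, has length 1.

*Part 2*: The measure $\rho=\frac1{4\pi}\Delta|\Phi|$ is positive, has mass $N$, and has Newtonian potential $1-|\Phi|$. The *charge distribution* $\mu_m$ of $m\in\mathcal M_N$ is the image of $\rho/N$ under $x\mapsto x/N$. For a probability measure $\mu$, set

$$U^\mu(y)=\int\frac{d\mu(y')}{|y-y'|},\qquad I(\mu)=\int|y|^2d\mu .$$

Thus $|\Phi|(Ny)=1-U^{\mu_m}(y)$. Define

$$\mathcal X=\{\mu:\ I(\mu)<\infty\text{ and }U^\mu\le1\text{ everywhere}\}.\tag{1.2}$$

Every $\mu_m$ lies in $\mathcal X$. So does every magnetic bag, a bag being the equilibrium measure of a compact set of capacity 1. The nested bags, planets and galaxies of [M2] also lie in $\mathcal X$. Convergence of measures refers to the Wasserstein distance $W_2$; it means weak convergence together with convergence of $I$.

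*Part 3*: For $\mu\in\mathcal X$ and a vector field $v\in L^2(\mu)$, define

$$\begin{aligned}\|v\|_\mu^2&=\int|v|^2d\mu-\frac12\iint\frac{|v(y)-v(y')|^2}{|y-y'|}\,d\mu\,d\mu\\&=\int(1-U^\mu)|v|^2d\mu+\iint\frac{v(y)\cdot v(y')}{|y-y'|}\,d\mu\,d\mu .\end{aligned}\tag{1.3}$$

Both terms of the second line are nonnegative. This is a continuum form of the Gibbons–Manton kinetic energy [GM]. On a bag, the first of the two terms vanishes, and what remains is the self-inductance of the current $v\mu$.

A *path* in $\mathcal X$ is a weakly continuous family $(\mu_s)_{s\in[0,1]}$ with vector fields $v_s$ such that $\partial_s\mu_s+\mathrm{div}(v_s\mu_s)=0$ and $\iint|v_s|^2d\mu_s\,ds<\infty$. Its length is $\int\|v_s\|_{\mu_s}ds$. By analogy with [BB], let $d(\mu,\mu')$ be the infimum of the lengths of paths in $\mathcal X$ from $\mu$ to $\mu'$. Lemma 2.1 shows that $d$ is a metric that induces the $W_2$ topology.

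*Part 4*: The first theorem holds in every charge.

**Theorem 1.1**: *If $m,m'\in\mathcal M_N$, then $d(\mu_m,\mu_{m'})\le d_N(m,m')$.*

The main theorem says that nothing is lost in this inequality when $N\to\infty$.

**Theorem 1.2**: *Let $\mu,\mu'\in\mathcal X$.*

- *There are $m_N\in\mathcal M_N$ with $\mu_{m_N}\to\mu$.*
- *Let $m_N,m_N'\in\mathcal M_N$ be any monopoles, with $N$ ranging over an infinite set, such that $\mu_{m_N}\to\mu$ and $\mu_{m'_N}\to\mu'$. Then $d_N(m_N,m_N')\to d(\mu,\mu')$.*

The first bullet is akin to the existence theorems of [T] and [SW]. The second is the principal new assertion. Its case $\mu=\mu'$ says that any two monopoles modelled on the same bag are at Riemannian distance $o(N^{3/2})$, however their Higgs zeros are arranged.

The space $\mathcal X$ is not locally compact, so Gromov–Hausdorff convergence is stated for compact pieces. Let $\mathcal X(R)$ be the subset where $\int|y|^4d\mu\le R$, and let $\mathcal M_N(R)$ be its preimage in $\mathcal M_N$.

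**Theorem 1.3**: *If $R>1$, then $(\mathcal M_N(R),d_N)$ converges to $(\mathcal X(R),d)$ in the Gromov–Hausdorff sense.*

The key to both theorems is that every monopole is close to a gas of separated unit monopoles.

**Theorem 1.4**: *Fix $R$ and $\varepsilon>0$, and let $N$ be sufficiently large. Every $m\in\mathcal M_N$ with $I(\mu_m)\le R$ is within $d_N$-distance $\varepsilon$ of a monopole with the following property: there are $N$ balls of radius $(\ln N)^{10}$, with centers at least $N^{1/20}$ apart, each having $\rho$-measure at least $1-\varepsilon$.*

No rate is claimed in Theorem 1.2, and the limit of the geodesic flow is not addressed.

Section 2 proves Theorem 1.1. Section 3 estimates the metric near separated monopoles, uniformly in $N$. It combines the gluing pattern of [JT] and [T] with the Hermitian metric method of [D2] and [J]. Section 4 proves Theorem 1.4 from the Ricci flatness of $\mathcal M_N$, without describing the fields of $m$. Section 5 proves Theorems 1.2 and 1.3.

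Throughout, $c_0>1$ is an absolute constant that may grow from line to line. From Section 3b on, $N$ is large.

## 2. The space $\mathcal X$

### a) The topology

**Lemma 2.1**: *The function $d$ is a metric on $\mathcal X$ that induces the $W_2$ topology. Moreover, $I\ge1$ and*

$$I(\mu')^{1/2}\le3I(\mu)^{1/2}+2d(\mu,\mu').\tag{2.1}$$

*Proof*: There are three steps.

Step 1: Along a path, $\partial_sU^{\mu_s}$ is minus the divergence of the Newtonian potential of $v_s\mu_s$. Its squared $L^2$ norm is at most $4\pi$ times the last term in (1.3). Hence $\|U^\mu-U^{\mu'}\|_{L^2}\le\sqrt{4\pi}\,d(\mu,\mu')$.

Step 2: Jensen's inequality and $U^\mu(0)\le1$ give $I\ge1$. Put $K(\mu)=I(\mu)-\iint|y-y'|\,d\mu\,d\mu$, so that $\frac12I-1\le K\le I$. Along a path, differentiation gives $dK/ds=2\langle y,v\rangle_\mu$, where $y$ is the position vector field. Since $\|y\|_\mu^2\le I$, the function $(K+2)^{1/2}$ is $\sqrt2$-Lipschitz. This implies (2.1).

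If $d(\mu_k,\mu)\to0$, then $I(\mu_k)$ is bounded and Step 1 gives weak convergence. The double integral in $K$ then converges, and so does $I$.

Step 3: Let $(Y,Y')$ be an optimal coupling of $\mu$ and $\mu'$, and let $W=W_2(\mu,\mu')$. Let $Z$ be independent of the coupling and uniform in the unit ball, and put $r=W^{1/3}$.

Move from $Y$ to $Y+rZ$. Dilate by $1+W/r^2$, interpolate linearly between $Y+rZ$ and $Y'+rZ$ at this scale, and undo the first two moves. Adding a multiple of $Z$ averages the potential over translates. The potential of $rZ$ has Lipschitz constant $r^{-2}$. So this path stays in $\mathcal X$. Its length is finite, and is at most $c_0W^{1/3}I(\mu)^{1/2}$ when $W\le1$. ∎

### b) Regular paths

**Lemma 2.2**: *Fix $\mu,\mu'\in\mathcal X$ and $\varepsilon>0$. There is a path $(\nu_s,v_s)$ of length less than $d(\mu,\mu')+\varepsilon$, with endpoints within $W_2$-distance $\varepsilon$ of $\mu$ and $\mu'$, such that $v$ is bounded and Lipschitz, $\nu_0$ has bounded density, and $\sup_{s,y}U^{\nu_s}(y)<1$.*

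*Proof*: Take a nearly shortest path and dilate it slightly, so that its potentials are uniformly below 1. By the superposition principle [AGS, Theorem 8.2.1], it is the law of a random $H^1$ path $\gamma$ that follows its vector field.

Let $\varpi_r$ be the probability density proportional to $\exp(-(1+|y/r|^2)^{1/2})$. The kernel $\Gamma_r=\varpi_r*\varpi_r*|y|^{-1}$ is bounded and Lipschitz, and it increases to $|y|^{-1}$ as $r\to0$. Approximate $\gamma$ in mean square $H^1$ norm by a random path $\zeta$ with finitely many values, all smooth. Set

$$\nu_s=\mathbb E\,\varpi_r(\cdot-\zeta_s),\qquad v_s\nu_s=\mathbb E\,[\dot\zeta_s\,\varpi_r(\cdot-\zeta_s)].$$

Then $v$ is bounded and Lipschitz because $|\nabla\varpi_r|\le\varpi_r/r$. For fixed $r$ and a close enough approximation, the potentials stay uniformly below 1. If $\zeta'$ is an independent copy of $\zeta$, the Cauchy–Schwarz inequality gives

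$$\|v_s\|^2_{\nu_s}\le\mathbb E|\dot\zeta_s|^2-\tfrac12\mathbb E\big[|\dot\zeta_s-\dot\zeta'_s|^2\,\Gamma_r(\zeta_s-\zeta'_s)\big].$$

Let $\zeta\to\gamma$ and then $r\to0$. The right side converges in $L^1(ds)$ to the squared speed of the dilated path. ∎

### c) The far field

Write $\sigma=\Phi/|\Phi|$ and $\nabla=\nabla_A$. Since $\Phi$ is covariantly harmonic, $4\pi\rho=|\Phi||\nabla\sigma|^2$ where $\Phi\ne0$. The next lemma is a version of the decay estimate in [JT] with constants independent of $N$.

**Lemma 2.3**: *There is an absolute constant $\kappa$ for which the following holds. Suppose that the integral of $1-|\Phi|$ over each ball of radius 2 centered in $\{|x|\ge T\}$ is at most $\kappa^{-1}$. Then $|\Phi|\ge\frac12$ and $|\nabla\sigma|^2\le\kappa e^{-(|x|-T)/2}$ where $|x|\ge T$.*

*Proof*: Put $B=\nabla\Phi$. The identity $\Delta|\Phi|^2=2|B|^2$ makes $B$ small in $L^2$ on the unit balls with these centers. The $\varepsilon$-regularity theorem [U] then makes $|B|+|\nabla B|$ small, so $|\Phi|\ge\frac12$.

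The Bochner formula has the form $\nabla_k\nabla_kB=[\Phi,[B,\Phi]]+[B,B]$. For $W=[\Phi,B]$, it implies

$$\big|\nabla_k\nabla_kW-|\Phi|^2W\big|\le c_0(|B|+|\nabla B|)(|W|+|\nabla W|).$$

Hence $\Delta|W|^2\ge\frac14|W|^2$. Compare $|W|^2$ with $e^{-(|x|-T)/2}$, and use $|W|=|\Phi|^2|\nabla\sigma|$. ∎

In particular, $\rho$ decays exponentially for each monopole.

### d) Proof of Theorem 1.1

Take a smooth path in $\mathcal M_N$ with velocity $\xi=(a,\eta)$, and write $u=|\Phi|$. Split $\xi$ into the part $\xi_\parallel=(a_\parallel,\eta_\parallel)$ along $\sigma$ and the orthogonal part $\xi_\perp$. Then $\partial_su=\eta_\parallel$.

The linearized equation is $*d_Aa-\nabla\eta+[\Phi,a]=0$. Its $\sigma$ component says that

$$\mathrm{curl}\,a_\parallel-\nabla\eta_\parallel=\sum_{\alpha=1,2}\big((\nabla\sigma)_\alpha\times a_\alpha-\eta_\alpha(\nabla\sigma)_\alpha\big),\tag{2.2}$$

where $\alpha$ labels components in an orthonormal basis of $\sigma^\perp$. The right side has norm at most $|\nabla\sigma||\xi_\perp|$.

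To deal with the zeros of $\Phi$, fix a smooth convex function $f_1$ that is constant on $[0,\frac12]$ and is the identity on $[1,\infty)$. Put $f=\varepsilon f_1(u/\varepsilon)$, and let primes denote derivatives in $u$. Define

$$4\pi\rho_f=\Delta f=f'u|\nabla\sigma|^2+f''|\nabla u|^2,\qquad4\pi j=\mathrm{curl}(f'a_\parallel)-\nabla(f'\eta_\parallel).$$

Then $\partial_s\rho_f+\mathrm{div}\,j=0$, and $\rho_f$ has mass $N$ and potential $1-f$. By (2.2) and Cauchy–Schwarz,

$$|4\pi j|^2\le4\pi\rho_f\,\big(u^{-1}f'|\xi_\perp|^2+f''|\xi_\parallel|^2\big).$$

The Fourier transform gives $\iint j(x)\cdot j(x')|x-x'|^{-1}\le\frac1{4\pi}\int f'^2|\xi_\parallel|^2$. So the rescaled measures $\rho_f$ form a path in $\mathcal X$ with squared speed at most

$$\frac{N^{-3}}{4\pi}\int\Big(\frac{ff'}u|\xi_\perp|^2+(ff''+f'^2)|\xi_\parallel|^2\Big).$$

Both coefficients are bounded independently of $\varepsilon$, and both equal 1 where $u\ge\varepsilon$. The zero set of the analytic function $u^2$ is null. Thus, as $\varepsilon\to0$, the resulting bound on the length tends to the $d_N$-length of the original path. The endpoints converge in $W_2$, and Lemma 2.1 completes the proof. ∎

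## 3. Dilute monopoles

### a) Donaldson's coordinates

Write points of $\mathbb R^3$ as $(z,t)\in\mathbb C\times\mathbb R$. On the rank 2 bundle $\mathcal E$ of a monopole, set $\mathcal D=(\nabla_1+i\nabla_2,\ \nabla_t-i\Phi)$. Two components of (1.1) say that these two operators commute. The third is an equation for the Hermitian metric $H$ on $(\mathcal E,\mathcal D)$.

Call a section *holomorphic* if $\mathcal D$ annihilates it. Tangent vectors are the $L^2$ variations $\xi$ of $\mathcal D$ that preserve commutativity to first order and obey $\mathcal D^*\xi=0$. Multiplication by $i$ is one of the complex structures of $\mathcal M_N$; let $\omega$ be its Kähler form. The following facts are from [D1], [Hu], [AH], [N] and [Bi2].

- There are holomorphic sections $\psi_\pm$ with $|\psi_\pm|\sim e^{\mp t/2}(2|t|)^{N/2}$ as $t\to\pm\infty$. Their phases are fixed by the framing and by requiring $\psi_-\wedge\psi_+$ to be a monic polynomial $q(z)$. This polynomial has degree $N$.
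- There is a unique polynomial $p$ of degree less than $N$ such that $q$ divides $\psi_--p\psi_+$. The map $m\mapsto p/q$ is a biholomorphism onto the space of based rational maps of degree $N$. Its differential along $\xi$ is computed from the solutions of $\mathcal D\dot\psi_\pm=-\xi\psi_\pm$ that are $o(|\psi_\pm|)$ as $t\to\pm\infty$.
- Where the roots $\beta_j$ of $q$ are distinct, write $p_j=p(\beta_j)=e^{w_j+i\theta_j}$ with $w_j$ and $\theta_j$ real. The holomorphic symplectic form is a constant multiple of $\sum d\beta_j\wedge d(w_j+i\theta_j)$.

Evaluating on translations shows that this constant has modulus independent of $N$. Consequently, the Riemannian volume is a multiple of Lebesgue measure in $(\beta,w,\theta)$, and for $i\ne j$,

$$|\partial/\partial\theta_j|\le c_0|\nabla\beta_j|,\qquad|\nabla(\beta_i-\beta_j)|\,|\nabla w_i|\ge c_0^{-1}.\tag{3.1}$$

Here the gradients are taken on $\mathcal M_N$. Also, $\omega$ is exact, because a rotation of $\mathbb R^3$ acts trivially on cohomology and can reverse the sign of $\omega$.

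**Lemma 3.1**: *Every monopole obeys $\sum|\beta_j|^2\le N^3I(\mu_m)$ and $|w_j|\le c_0N^{3/2}I(\mu_m)^{1/2}$.*

*Proof*: Put $\hat h_\pm=\mp\frac t2+\frac12\int\ln\big(|x-x'|\pm(t-t')\big)d\rho(x')$. Then $\partial_t\hat h_\pm=\mp\frac12|\Phi|$, whereas $|\partial_t\ln|\psi_\pm||\le\frac12|\Phi|$. The difference $\hat h_\pm-\ln|\psi_\pm|$ vanishes at $t=\pm\infty$, so it is nonnegative. Adding the two inequalities gives $\ln|q|\le\int\ln|z-z'|\,d\rho$.

Averaging over $|z|=r$ gives $\sum\ln^+(|\beta_j|/r)\le\int\ln^+(|z'|/r)\,d\rho$. Integrate against $4r\,dr$ to get the first claim.

Chebyshev's inequality shows that Lemma 2.3 applies with $T=c_0N^{3/2}I^{1/2}$. On a vertical ray where $t\ge2T$, the decaying solution $\psi_+$ therefore makes an exponentially small angle with the negative eigenline of $i\Phi$. So $\ln|\psi_+|\ge\hat h_+-c_0$ there. At the point $(\beta_j,2T)$,

$$w_j=\ln|\psi_-|-\ln|\psi_+|\le2T-\int\operatorname{arsinh}\frac{2T-t'}{|\beta_j-z'|}\,d\rho+c_0\le2T+c_0 .$$

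The last step uses the decay of $\rho$ where $t'>2T$. The lower bound is symmetric. ∎

### b) The gluing proposition

Set

$$\ell=N^{1/20},\qquad b=(\ln N)^{10},\qquad\delta=(\ln N)^{-8}.$$

Let $\Theta=(x_1,\dots,x_N)$ be a configuration of points $x_j=(\beta_j,t_j)$. Write $r_{ij}=|x_i-x_j|$ and $\beta_{ij}=\beta_i-\beta_j$, and put

$$\lambda_j=1-\sum_{i\ne j}\frac1{r_{ij}},\qquad w_j(\Theta)=t_j-\sum_{i\ne j}\operatorname{arsinh}\frac{t_j-t_i}{|\beta_{ij}|}.$$

Three conditions on $\Theta$ are used.

- It is *sparse* if all $r_{ij}\ge\ell$ and all $\lambda_j\ge\delta$.
- It is *dilute* if it is sparse and all $|\beta_{ij}|\ge N^{-3}$.
- It is *admissible* if all $r_{ij}\ge\ell/2$, $\lambda_j\ge\delta/2$ and $|\beta_{ij}|\ge N^{-30}$.

A monopole *lies over* $\Theta$ if its coordinates are $(\beta,w(\Theta),\theta)$ for some $\theta$. Let $B_j$ be the ball of radius $b$ about $x_j$. For $v\in(\mathbb R^3)^N$, set

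$$G_\Theta(v)=\sum\lambda_j|v_j|^2+\sum_{i\ne j}\frac{v_i\cdot v_j}{r_{ij}}\le|v|^2 .$$

**Proposition 3.2**: *Let $\Theta$ be admissible.*

- *A monopole over $\Theta$ has $\rho(B_j)\ge1-b^{-1}$ for each $j$. If all $|x_j|\le RN$ with $R\ge1$, then Lemma 2.3 applies to it with $T=c_0RN$.*
- *There is a vector $\varsigma\in\mathbb R^N$, depending on $\Theta$ and linearly on $v$, with the following property. A path of monopoles over admissible configurations that pass through $\Theta$ with velocity $v$ has Riemannian speed at most*

$$\big(G_\Theta(v)+c_0b^{-1}|v|^2\big)^{1/2}+c_0b^{1/2}|\dot\theta-\varsigma| .\tag{3.2}$$

The rest of this section proves the proposition.

### c) An approximate metric

Fix a monopole over $\Theta$. The four parts below construct a second metric on its bundle $(\mathcal E,\mathcal D)$. Write $r_j=|x-x_j|$ and $\tau_j=t-t_j$, and let $\Omega$ be the set where all $r_j>b/2$.

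*Part 1*: The Dirac monopole with poles $\Theta$ is a reducible solution on a rank 2 bundle $\mathcal L$, with scalar Higgs field $\phi=1-\sum r_i^{-1}$. It has orthogonal holomorphic sections $e_\pm$ with

$$|e_\pm|^2=e^{\mp t}\prod(r_i\pm\tau_i),\qquad e_-\wedge e_+=q .$$

The section $e_-$ vanishes on the vertical ray above each $x_i$, and $e_+$ vanishes on the ray below. Put $h=\ln(|e_-|/|e_+|)$, so that $\partial_th=\phi$. Note that $w_j(\Theta)$ is the value at $x_j$ of $h$ with the $j$-th factor omitted.

Admissibility gives $\sum_{i\ne j}r_{ij}^{-2}\le2/\ell$. So $\phi+r_j^{-1}=\lambda_j+O(b/\ell)$ on $B_j$, and the minimum principle gives $\phi\ge\delta/4$ on $\Omega$.

Let $\mathcal L_j$ be the Dirac monopole with the single pole $x_j$ and mass $\lambda_j$. Its sections $e^j_\pm$ have squared norms $e^{\mp\lambda_j\tau_j}(r_j\pm\tau_j)$. In the spherically symmetric gauge, the Prasad–Sommerfield monopole $\mathcal P_j$ with this center and mass lives on the same Hermitian bundle. Its fields differ from those of $\mathcal L_j$ by $O(e^{-\lambda_jr_j})$ where $r_j\ge b/2$. Direct differentiation shows that

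$$\psi^j_\pm=(1-e^{-2\lambda_jr_j})^{-1/2}\big(e^j_\pm+e^{-\lambda_j(r_j\pm\tau_j)}e^j_\mp\big)\tag{3.3}$$

are smooth holomorphic sections of $\mathcal P_j$. Their wedge product is $z-\beta_j$, and they agree where $z=\beta_j$.

*Part 2*: Let $\chi_i(z)$ be a standard cut-off, equal to 1 within $N^{-31}$ of $\beta_i$ and to 0 beyond twice that distance. Set

$$\tilde\psi_-=\psi_--\sum_{t_i<t}p_i\chi_i\psi_+,\qquad\tilde\psi_+=\psi_+-\sum_{t_i>t}p_i^{-1}\chi_i\psi_- .\tag{3.4}$$

These sections have wedge product $q$. Near the lines $z=\beta_i$ they are holomorphic and vanish where $e_\mp$ do. So the rule $e_\pm\mapsto\tilde\psi_\pm$ defines a smooth unimodular isomorphism $\mathcal T_\infty:\mathcal L\to\mathcal E$ over $\Omega$.

Now fix $j$. Write $q=(z-\beta_j)q_<q_>$, where $q_<$ collects the other roots with $t_i\le t_j$. Define $u_j$ on $B_j$ by $|e_-|=e^{u_j}|q_<e^j_-|$. Explicitly,

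$$2u_j=t-\lambda_j\tau_j-\sum\nolimits_<\ln(r_i+\tau_i)+\sum\nolimits_>\ln(r_i-\tau_i).$$

This function is smooth, its derivatives of orders two and higher are $O(1/\ell)$, and $\partial_tu_j(x_j)=0$. So its first order Taylor polynomial at $x_j$ is $\mathrm{Re}\,c_j(z)$ for an affine holomorphic function $c_j$. By the definition of $w_j(\Theta)$, the imaginary constant in $c_j$ can be chosen so that $e^{2c_j}q_</q_>=p_j$ at $\beta_j$. The rule

$$e_-\mapsto e^{c_j}q_<e^j_-,\qquad e_+\mapsto e^{-c_j}q_>e^j_+$$

defines a holomorphic isomorphism $D_j:\mathcal L\to\mathcal L_j$ over $B_j-x_j$. It is an isometry up to $O(b^2/\ell)$ in $C^2$.

Finally, define $\mathcal T_j:\mathcal P_j\to\mathcal E$ over $B_j$ by sending $e^{c_j}q_<\psi^j_-$ and $e^{-c_j}q_>\psi^j_+$ to the sections (3.4) with the $i=j$ terms omitted. The two pairs have the same wedge product. Near each line $z=\beta_i$ they are holomorphic, and on it they obey the same linear relation. So $\mathcal T_j$ is a smooth unimodular isomorphism.

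*Part 3*: Call a term *negligible* if it and its first three derivatives, in $x$ and in $(\Theta,\theta)$, are bounded by

$$N^{c_0}\sum_{i:\ r_i\ge b/2}e^{-\delta r_i/c_0}.$$

Since $\delta b=(\ln N)^2$, such a term is smaller than any power of $N$, both pointwise and in $L^1$. This part proves the following claim.

$$\begin{gathered}\mathcal T_\infty\text{ and }\mathcal T_j\text{ intertwine the operators }\mathcal D\text{ up to negligible terms,}\\\text{and }\mathcal T_\infty^{-1}\mathcal T_jD_j-1\text{ is negligible on }B_j\cap\Omega.\end{gathered}\tag{3.5}$$

The intertwining errors are supported where some $d\chi_i\ne0$ and $r_i\ge b/2$. Above $x_i$, such an error has norm at most $N^{c_0}e^{w_i-h}$.

To bound this, integrate $\partial_th$ upward from height $t_i$, treating the $i$-th factor separately. That factor contributes at least $-c_0\ln(N\tau_i)$. The remainder of $\partial_th$ is at least $\delta/4$, except in the other balls $B_k$, where it is at least $\delta/4-r_k^{-1}$. Each such ball costs at most $c_0\ln N$, because the line stays $N^{-31}$ away from its center. At most $1+c_0\tau_i/\ell$ balls are met. Hence

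$$h-w_i\ge\delta\tau_i/8-c_0\ln N .$$

The region below $x_i$ is symmetric. Each derivative costs only a power of $N$.

For the second assertion in (3.5), invert (3.3). Up to factors $1+O(e^{-\lambda_jr_j})$, the difference $(\mathcal T_jD_j-\mathcal T_\infty)e_-$ is the modified section $\psi_+$ multiplied by

$$p_j\chi_j1_{\tau_j>0}-e^{2c_j}\frac{q_<}{q_>}\,e^{-\lambda_j(r_j-\tau_j)}.$$

Near the ray above $x_j$, this function is smoothly divisible by $z-\beta_j$. Also $|e^j_+|/|e^j_-|=e^{-\lambda_j\tau_j}(r_j+\tau_j)/|z-\beta_j|$. So the corresponding endomorphism is bounded, with its derivatives, by $N^{c_0}e^{-\lambda_jr_j/2}$. The case of $e_+$ is symmetric.

*Part 4*: Transport the model metrics to $\mathcal E$ by $\mathcal T_\infty$ and the $\mathcal T_j$. Interpolate geodesically between them on the shells $B_j\cap\Omega$, and call the result $H_0$. Let $\mathfrak e$ be the norm of its error in the third component of (1.1).

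By (3.5), $\mathfrak e$ is negligible apart from a term of size $c_0b^2/\ell$ on the shells. Admissibility gives $\sum_j(b+r_j)^{-1}\le c_0$. So the Newtonian potential of $\mathfrak e$ is at most $c_0b^5/\ell$.

### d) Comparison with the true metric

Put $g=H_0^{-1}H$. First, $g\to1$ at infinity. Indeed, the proof of Lemma 3.1 shows that $|\psi_+|^2\sim e^{-t}(|x|+t)^N$ for $H$ as $x\to\infty$ with $t\ge0$. The same is true for $H_0$. When $|z|\to\infty$, the sections $\psi_\pm$ are asymptotically orthogonal for both metrics. When $z$ is bounded and $t\to\infty$, this holds instead for $\psi_+$ and any fixed holomorphic section whose wedge product with $\psi_+$ is 1. Both metrics have determinant 1, so they agree in the limit. The region $t\le0$ is symmetric.

The inequalities of Donaldson and Simpson ([D2] and [S, Lemma 3.1]), applied to translation invariant data on $\mathbb C^2$, read

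$$\Delta\ln\mathrm{tr}\,g\ge-c_0\mathfrak e,\qquad\Delta\,\mathrm{tr}\,g\ge c_0^{-1}|g^{-1/2}\mathcal Dg|^2-c_0\mathfrak e\,\mathrm{tr}\,g .$$

The first inequality and the maximum principle give

$$0\le\mathrm{tr}\,g-2\le c_0b^5/\ell .\tag{3.6}$$

Integrating the second against a cut-off then bounds the $L^2$ norm of $\mathcal Dg$ on any ball of radius $b$ by $b^{c_0}\ell^{-1/2}$. If $\Phi_0$ is the Higgs field of $H_0$, then $\Phi-\Phi_0$ is $O(|\mathcal Dg|)$. So $|\Phi|-|\Phi_0|$ obeys the same $L^2$ bound.

Let $\chi$ be a cut-off equal to 1 where $r_j\le b/4$ and supported where $r_j\le b/2$. Then $4\pi\rho(B_j)\ge\int|\Phi|\Delta\chi$. The corresponding integral for $\mathcal P_j$ is $4\pi$ up to an error smaller than any power of $N$. This gives $\rho(B_j)\ge1-b^{-1}$.

If all $|x_j|\le RN$, then $1-\phi$ is as small as Lemma 2.3 requires where $|x|\ge c_0RN-2$. The first bullet of Proposition 3.2 follows.

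### e) The speed of a path

The proof of (3.2) has four steps.

Step 1: Suppose that the bundles $\mathcal E$ along the path carry a covariant derivative $\nabla_s$ that preserves the volume form. Assume that $\xi=[\nabla_s,\mathcal D]$ is in $L^2$ and tends to zero at infinity, and that $\nabla_s\psi_\pm=o(|\psi_\pm|)$ as $t\to\pm\infty$. Then the squared speed is at most $\frac1{4\pi}\int|\xi|_H^2$.

To see this, note that $\|\mathcal DY\|_2^2=\|\nabla Y\|_2^2+\|[\Phi,Y]\|_2^2$ for compactly supported trace free endomorphisms $Y$. Minimize $\|\xi-\mathcal DY\|_2$ over the completion of such $Y$. The minimizer is in $L^6$, so local elliptic estimates show that it tends to zero at infinity. Then $\xi-\mathcal DY$ is a tangent vector. The sections $(\nabla_s+Y)\psi_\pm$ show that it has the same effect on $p/q$ as the velocity of the path. It therefore is that velocity.

By (3.6), the norms may be computed with $H_0$ in place of $H$.

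Step 2: The line bundle underlying $\mathcal L$ is a tensor product of pull-backs of one Dirac bundle by the maps $(x,s)\mapsto x-x_i(s)$. This gives it a derivative $\nabla_s$. The resulting variation is $\sum\xi_i$, where $\xi_i$ is the translation mode of the $i$-th pole. Integration by parts gives

$$|\xi_i|=|v_i|r_i^{-2},\qquad\int\langle\xi_i,\xi_k\rangle=4\pi\frac{v_i\cdot v_k}{r_{ik}}\quad(i\ne k).\tag{3.7}$$

Likewise, $\mathcal P_j$ and $\mathcal L_j$ are pull-backs by $(x,s)\mapsto\lambda_j(s)(x-x_j(s))$. The variation of $\mathcal P_j$ is its translation mode plus a term bounded pointwise by $c_0|\dot\lambda_j|$. The translation mode has squared $L^2$ norm $4\pi\lambda_j|v_j|^2$ and size at most $c_0|v_j|r_j^{-2}$.

Put $\gamma_j=\sum_{i\ne j}(|v_i|+|v_j|)r_{ij}^{-2}$. Then $|\dot\lambda_j|\le\gamma_j$, and Schur's test gives $\sum\gamma_j^2\le c_0\ell^{-2}|v|^2$.

Step 3: Keep the factorization of $q$ in Section 3c fixed near the given value of $s$. The logarithmic derivative of $D_j$ along $\nabla_s$ is diagonal. Its first entry has the form

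$$\partial_sc_j+\tfrac12\partial_s(\lambda_j\tau_j)+\sum_{i\ne j}\alpha_i(x-x_i)\cdot v_i .$$

Here $\alpha_i$ is a connection form of the Dirac bundle that is homogeneous of degree $-1$ and regular on $B_j$. So this entry has gradient $O(\gamma_j)$. At $x_j$ it is purely imaginary, because $D_j$ is an isometry there to first order. By the choice of $c_j$, its value at $x_j$ is $\frac i2(\dot\theta_j-\varsigma_j)$, where $\varsigma_j$ is linear in $v$ and independent of $\theta$. This defines $\varsigma$.

Step 4: Transport these derivatives to $\mathcal E$ and patch them on the shells, using cut-offs with gradient $O(1/b)$. The result meets the conditions of Step 1, since $\nabla_se_\pm=O(|t|^{-1})e_\pm$ as $t\to\pm\infty$. By (3.5) and Step 3, its variation is the patched model variation, plus negligible terms, plus a term of size $c_0(b^{-1}|\dot\theta_j-\varsigma_j|+\gamma_j)$ on the $j$-th shell.

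The part that is linear in $\dot\theta-\varsigma$ has $L^2$ norm at most $c_0b^{1/2}|\dot\theta-\varsigma|$. For the rest, the balls contribute at most $4\pi\sum\lambda_j|v_j|^2$, and the cross terms (3.7) contribute $4\pi\sum_{i\ne k}v_i\cdot v_k/r_{ik}$. The remaining contributions are of two kinds.

- The squares of the translation modes, integrated where $r_j\ge b/2$, total at most $c_0b^{-1}|v|^2$.
- All other terms, including the removal of the balls from the integrals (3.7), total at most $c_0\sum(b|v_j|\gamma_j+b^3\gamma_j^2)$, which is smaller.

This proves (3.2). ∎

## 4. Every monopole is near a dilute one

Theorem 1.4 follows from the first bullet of Proposition 3.2 and the next proposition.

**Proposition 4.1**: *Fix $R$ and $\varepsilon\in(0,1)$, and let $N$ be sufficiently large. Each $m\in\mathcal M_N$ with $I(\mu_m)\le R$ is within $d_N$-distance $21\varepsilon$ of a monopole over a dilute configuration.*

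In this section, $c$ denotes constants that depend only on $R$. Fixing $(\beta,w)$ and varying $\theta$ gives an $N$-torus in $\mathcal M_N$, which carries its flat probability measure. Call $\beta$ *good* if

$$\sum_{i\ne j}|\beta_{ij}|^{-3/4}\le N^{9/5}.\tag{4.1}$$

A good $\beta$ has all $|\beta_{ij}|\ge N^{-3}$.

### a) A torus near $m$

**Lemma 4.2**: *There is a torus with good $\beta$ such that its points within $d_N$-distance $20\varepsilon$ of $m$ have measure at least $\alpha=\exp(-c\varepsilon^{-4})$.*

*Proof*: There are three steps.

Step 1: Let $k_\tau$ be the heat kernel of $\mathcal M_N$ based at $m$, and let $\mathbb E_\tau$ denote integration against it. The manifold is complete and Ricci flat, of dimension $4N$. Laplacian comparison and the Li–Yau inequality [LY] give, for $\tau\le\varepsilon^2N^2$,

$$\mathbb E_\tau\,d_N(m,\cdot)^2\le8\varepsilon^2,\qquad\int\frac{|\nabla k_\tau|^2}{k_\tau}\le\frac{2N}\tau .\tag{4.2}$$

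Consider the three functions

$$\sum|\beta_j|^2,\qquad\sum w_j^2,\qquad\sum_{i\ne j}|\beta_{ij}|^{1/2}.$$

They are continuous and plurisubharmonic, hence subharmonic. By Theorem 1.1, (2.1) and Lemma 3.1, they are bounded by $c(1+d_N(m,\cdot)^2)$ times $N^3$, $N^4$ and $N^{5/2}$ respectively.

Any such function $F$ obeys $\int_0^T\mathbb E_\tau\Delta F\,d\tau\le\mathbb E_TF$, by Itô's formula. Here the singular part of $\Delta F$ is nonnegative and can be dropped. Take $T=\varepsilon^2N^2$. There is then a time $\tau\in[T/2,T]$ at which

$$\begin{gathered}\mathbb E_\tau\sum|\nabla\beta_j|^2\le c\varepsilon^{-2}N,\qquad\mathbb E_\tau\sum|\nabla w_j|^2\le c\varepsilon^{-2}N^2,\\\mathbb E_\tau\sum_{i\ne j}|\beta_{ij}|^{-3/2}|\nabla\beta_{ij}|^2\le c\varepsilon^{-2}N^{1/2}.\end{gathered}\tag{4.3}$$

Step 2: The second inequality in (3.1), the last two in (4.3), and Cauchy–Schwarz give

$$\mathbb E_\tau\sum_{i\ne j}|\beta_{ij}|^{-3/4}\le c\varepsilon^{-2}(N^{1/2}\cdot N^3)^{1/2}=c\varepsilon^{-2}N^{7/4}.$$

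So $\beta$ is good with probability $1-o(1)$.

Let $f$ be $k_\tau$ times a standard cut-off that equals 1 where $d_N(m,\cdot)\le10\varepsilon$ and vanishes where $d_N(m,\cdot)\ge20\varepsilon$. By (4.2), the integral of $f$ over the good set is at least $\frac12$.

Let $\nabla_\theta$ be the flat gradient along the tori. By (3.1), $|\nabla_\theta f|\le c_0|\nabla f|(\sum|\nabla\beta_j|^2)^{1/2}$. So (4.2) and (4.3) give

$$\int|\nabla_\theta f|\le c\,(\varepsilon^{-2}N^{-1})^{1/2}(\varepsilon^{-2}N)^{1/2}=c\varepsilon^{-2}.\tag{4.4}$$

This bound is independent of $N$.

Step 3: The flat $N$-torus is the image of Gaussian space under a map whose Lipschitz constant is independent of $N$. The Gaussian isoperimetric inequality [L] and the coarea formula therefore imply the following. If a Lipschitz function $f\ge0$ on the torus is positive on a set of measure at most $\alpha\le\frac12$, then

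$$\int|\nabla_\theta f|\ge c_0^{-1}\big(\ln\tfrac1\alpha\big)^{1/2}\int f .$$

Suppose that this hypothesis holds on every torus with good $\beta$. The Riemannian volume is Lebesgue measure in $(\beta,w,\theta)$, so the inequality can be integrated over these tori. Then (4.4) gives $\ln\frac1\alpha\le c\varepsilon^{-4}$. Increasing $c$ proves the lemma. ∎

### b) Choosing the heights

For $w\in\mathbb R^N$, write $\Lambda(w)=|w|+N^{3/2}\ln N$.

**Lemma 4.3**: *Suppose that $\beta$ is good and $|w|\le N^4$. There is a vector of heights $t\in\mathbb R^N$ such that $\Theta=((\beta_j,t_j))_j$ is dilute and*

$$|(1-\delta)t-w|\le c_0N^{3/2}\ln N,\qquad|w(\Theta)-w|\le c_0\delta\Lambda(w).$$

*Proof*: Fix an even bump function $\chi$ with values in $[0,1]$, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Let $g_{ij}$ be an even function on $\mathbb R$ with

$$g_{ij}''(\tau)=(\tau^2+|\beta_{ij}|^2)^{-1/2}+1_{|\beta_{ij}|<\ell}\,\chi(\tau/\ell).$$

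Choose $t$ to minimize

$$\tfrac12(1-\delta)|t|^2-\sum_{i<j}g_{ij}(t_i-t_j)-w\cdot t .$$

A minimizer exists because $g_{ij}$ grows like $|\tau|\ln|\tau|$. The diagonal entries of the Hessian there are nonnegative, so $\sum_{i\ne j}g_{ij}''(t_i-t_j)\le1-\delta$. This forces both $\lambda_j\ge\delta$ and $r_{ij}\ge\ell$. Thus $\Theta$ is dilute.

Let $n_j$ be the number of $i\ne j$ with $|\beta_{ij}|<\ell$. The vanishing of the gradient says that

$$w_j(\Theta)=w_j+\delta t_j+O(\ell n_j).\tag{4.5}$$

By (4.1), $\ell^2\sum n_j^2\le\ell^2N\cdot\ell^{3/4}N^{9/5}\le\delta^2N^3$.

Applying (4.5) to the largest $|t_j|$ shows that all $|t_j|\le N^5$. So each inverse hyperbolic sine in $w_j(\Theta)$ is at most $c_0\ln N$ in absolute value. Both estimates now follow from (4.5). ∎

### c) Moving the torus

The metric is not known along the segment from $w$ to $w(\Theta)$. The next lemma bounds its average by a convexity argument.

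**Lemma 4.4**: *Suppose that $\beta$ is good and $|w|\le N^3$. Let $\Theta_0$ be given by Lemma 4.3, and put $w_0=w(\Theta_0)$. The average over $\theta$ of the Riemannian length of the straight segment from $(\beta,w,\theta)$ to $(\beta,w_0,\theta)$ is at most $c_0(\ln N)^{-3/2}\Lambda(w)$.*

*Proof*: Write $\Lambda=\Lambda(w)$. There are three steps.

Step 1: Write $\omega=d\vartheta$. Define $\Pi(\beta,w)\in\mathbb R^N$ by letting $\Pi_j$ be the average of $\vartheta(\partial/\partial\theta_j)$ over the torus. For $V\in\mathbb R^N$, put $Z_V=\sum V_j\,\partial/\partial\theta_j$. Along any path of tori, parametrized compatibly with translations in $\theta$, Cartan's formula gives

$$\frac d{ds}\,\Pi\cdot V=\text{the average of }\omega(\partial_s,Z_V).\tag{4.6}$$

On the segment $w+sV$ with $\beta$ and $\theta$ fixed, the complex structure sends $\partial_s$ to $Z_V$. Therefore, omitting $\beta$ from the notation,

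$$\big(\Pi(w+V)-\Pi(w)\big)\cdot V=\text{the average of }\int_0^1|\partial_s|^2ds\ \ge0 .\tag{4.7}$$

Step 2: Let $\Theta_1$ be a second dilute configuration with the same $\beta$, whose height vector has norm at most $c_0\Lambda$. Put $w_1=w(\Theta_1)$. The claim is that

$$|\Pi(w_1)-\Pi(w_0)|\le c_0b^{1/2}\Lambda .\tag{4.8}$$

Choose $N$ points $y_j$ of a square lattice in the horizontal disc of radius $c_0N$, with spacing at least $\sqrt N$ and with $\sum_{i\ne j}|y_i-y_j|^{-1}\le\frac12$. Label them to minimize $\sum|\beta_j-y_j|^2$. Then $\beta_{ij}\cdot(y_i-y_j)\ge0$. So the motion $\beta_j+sy_j$ increases all horizontal distances, and these are at least $|y_i-y_j|$ when $s=1$.

Apply this motion to $\Theta_0$, change the heights linearly to those of $\Theta_1$, and reverse the horizontal motion. The result is a path of dilute configurations of Euclidean length at most $c_0\Lambda$. Lift it with $\dot\theta=\varsigma$. By (3.2), $|\partial_s|\le2|v|$ and $|Z_V|\le c_0b^{1/2}|V|$ along the lift. So (4.6) gives (4.8).

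Step 3: Let $n$ be a unit vector in the direction of $\Pi(w)-\Pi(w_0)$. Apply Lemma 4.3 to $w+\Lambda n$ to obtain $\Theta_1$ with $|w_1-w-\Lambda n|\le\Lambda/2$. By (4.7) and (4.8),

$$\tfrac12\Lambda\,|\Pi(w)-\Pi(w_0)|\le\big(\Pi(w)-\Pi(w_0)\big)\cdot(w_1-w)\le\big(\Pi(w_1)-\Pi(w_0)\big)\cdot(w_1-w)\le c_0b^{1/2}\Lambda^2 .$$

Now use (4.7) with $V=w_0-w$, whose norm is at most $c_0\delta\Lambda$. The average squared length of the segments is at most $c_0\delta b^{1/2}\Lambda^2$, and $\delta b^{1/2}=(\ln N)^{-3}$. ∎

### d) Proof of Proposition 4.1

Take the torus $(\beta,w)$ from Lemma 4.2. Lemma 3.1 gives $|w|\le cN^2$, so Lemma 4.4 applies. Among the points of the torus within $20\varepsilon$ of $m$, one has a segment whose length is at most $\alpha^{-1}$ times the average. The far end of this segment is a monopole $m'$ over $\Theta_0$, and

$$d_N(m,m')\le20\varepsilon+c_0\alpha^{-1}(\ln N)^{-3/2}N^{-3/2}\Lambda .\tag{4.9}$$

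It remains to bound $\Lambda$. Proposition 3.2 gives $|t|^2\le c_0N^3I(\mu_{m'})$ for the heights of $\Theta_0$. By Lemma 4.3, Theorem 1.1 and (2.1),

$$N^{-3/2}\Lambda\le c\big(\ln N+d_N(m,m')\big).$$

Insert this in (4.9). As $\alpha$ is independent of $N$, the result is $d_N(m,m')\le20\varepsilon+o(1)$. ∎

## 5. Proofs of Theorems 1.2 and 1.3

For a configuration $\Theta$, let $\nu_\Theta$ be the uniform probability measure on the points $x_j/N$.

### a) Paths of configurations

**Lemma 5.1**: *Suppose that two dilute configurations are joined by a Lipschitz path of sparse configurations, with velocity $v$ and Euclidean length $S\le N^2$. Then any monopoles over the two endpoints are at $d_N$-distance at most*

$$N^{-3/2}\Big(\int G_\Theta(v)^{1/2}ds+c_0b^{-1/2}S\Big)+o(1).$$

*Proof*: First, $G_\Theta\ge0$ for sparse $\Theta$. This follows by spreading each point over a sphere of radius $\ell/2$, since the Coulomb kernel is positive and $\delta>2/\ell$.

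Shift the trajectories by independent constant horizontal vectors, uniform in the disc of radius $N^{-4}$. The probability that a given pair ever has $|\beta_{ij}|<N^{-30}$ is at most $c_0N^{8}\cdot N^{2}\cdot N^{-30}$. So some choice of shifts gives an admissible path. The shift changes $G_\Theta(v)$ by at most $N^{-4}|v|^2$, and it can be undone at the endpoints through admissible configurations.

Lift the path with $\dot\theta=\varsigma$ and apply (3.2). The phases at the far end can then be corrected along a path of length at most $c_0(bN)^{1/2}$. ∎

Call a sequence of configurations *evenly spaced* if all $r_{ij}\ge cN^{2/3}$, for some $c>0$ independent of $N$. Any probability measure with bounded density and finite $I$ is the limit of $\nu_{\Theta_N}$ for such a sequence. To see this, place a lattice of suitable spacing in each cube of a fine grid.

If $\Theta_N$ is evenly spaced and $\nu_{\Theta_N}\to\nu$, then

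$$\max_j\big|\lambda_j-1+U^\nu(x_j/N)\big|\to0 .\tag{5.1}$$

Indeed, the points within distance $rN$ of $x_j$ contribute $O(r^2)$ to $\lambda_j$, and the kernel truncated at scale $r$ is bounded and Lipschitz. The same truncation shows that if $v$ is a bounded Lipschitz vector field and $v_j=Nv(x_j/N)$, then

$$N^{-3}G_{\Theta_N}\big((v_j)_j\big)\to\|v\|_\nu^2 .\tag{5.2}$$

**Lemma 5.2**: *Suppose that $\Theta_N$ and $\Theta_N'$ are sparse, and that $\nu_{\Theta_N}$ and $\nu_{\Theta'_N}$ converge to the same measure $\mu$. After relabeling, they are joined by paths of sparse configurations of Euclidean length $o(N^{3/2})$.*

*Proof*: Any limit of measures $\nu_\Theta$ with $\Theta$ sparse has potential at most 1. This is because $\phi\ge0$ on $\Omega$, and the complement of $\Omega$ has volume $o(N^3)$.

Choose evenly spaced points $y_j$ in the ball of radius $N$ whose measures converge to the uniform measure on the unit ball. Match them optimally with $\Theta_N$, so that $(x_i-x_j)\cdot(y_i-y_j)\ge0$. Fix $r\in(0,1)$. Move $x_j$ linearly to $x_j+ry_j$, and then dilate by $1+r$.

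All mutual distances increase along this path, so it remains sparse. Its length is at most $c_0rN^{3/2}(I(\mu)^{1/2}+o(1))$, and its endpoint is evenly spaced. The optimal plan from the uniform measure to $\mu$ is unique and stable [AGS]. So the measures of the endpoints converge to a measure $\mu^r$ that depends only on $\mu$ and $r$. Its potential is at most $(1+r)^{-1}$.

Do the same with $\Theta'_N$. Match the two endpoints optimally and interpolate linearly. This segment has length $o(N^{3/2})$. By monotonicity of the matching, its least separation is at least $2^{-1/2}$ times that of the endpoints. By (5.1) it is sparse. Finally, let $r\to0$ slowly as $N\to\infty$. ∎

### b) Proof of Theorem 1.2

The proof has three steps.

Step 1: This step proves the first bullet. As in [SW], it suffices to treat a strictly positive Higgs field and then diagonalize. Truncation, dilation and mollification show that the compactly supported measures with bounded density and $\sup U^\mu<1$ are dense in $\mathcal X$.

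For such a $\mu$, take evenly spaced $\Theta_N$ in a ball of radius $O(N)$, with $\nu_{\Theta_N}\to\mu$. These are sparse by (5.1). Random horizontal shifts of size at most 1 make them dilute. Let $m_N$ lie over $\Theta_N$. By Proposition 3.2, $\mu_{m_N}\to\mu$ weakly, with uniformly exponentially small tails. Hence all moments converge.

Step 2: Now take sequences as in the second bullet. Theorem 1.1 and Lemma 2.1 give $\liminf d_N(m_N,m'_N)\ge d(\mu,\mu')$.

For the opposite inequality, use Proposition 4.1 to move $m_N$ and $m_N'$ by $o(1)$ to monopoles over dilute configurations $\Theta_N$ and $\Theta_N'$. By Theorem 1.1 and Lemma 2.1, their charge distributions still converge to $\mu$ and $\mu'$.

By Proposition 3.2, the charge distribution of a monopole over $\Theta_N$ dominates $1-b^{-1}$ times a measure obtained from $\nu_{\Theta_N}$ by moving mass at most $b/N$. So $\nu_{\Theta_N}\to\mu$ weakly, with uniformly integrable second moments, and hence in $W_2$. Likewise $\nu_{\Theta_N'}\to\mu'$.

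Step 3: Fix an integer $k$, and take the path $(\nu_s,v_s)$ of Lemma 2.2 with $\varepsilon=1/k$. Approximate $\nu_0$ by evenly spaced configurations, and move their points by the flow of $v$, rescaled by $N$. The flow is bi-Lipschitz. So the configurations remain evenly spaced, and their measures converge to $\nu_s$ uniformly in $s$.

By (5.1) and (5.2), for large $N$ this is a path of sparse configurations with

$$N^{-3/2}\int G_\Theta^{1/2}ds\le d(\mu,\mu')+2/k .$$

Its Euclidean length is at most $C_kN^{3/2}$, with $C_k$ independent of $N$.

Let $k\to\infty$ with $N$, so slowly that these statements hold, that $C_kb^{-1/2}\to0$, and that the measures of the endpoints converge to $\mu$ and $\mu'$. Lemma 5.2 joins the endpoints to $\Theta_N$ and $\Theta_N'$. Applying Lemma 5.1 to the concatenated path gives $\limsup d_N(m_N,m_N')\le d(\mu,\mu')$. ∎

### c) Proof of Theorem 1.3

The set $\mathcal X(R)$ is $W_2$-compact, hence $d$-compact. This compactness and the second bullet of Theorem 1.2 imply that

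$$\sup_{m,m'\in\mathcal M_N(R)}\big|d_N(m,m')-d(\mu_m,\mu_{m'})\big|\to0 .$$

It remains to show that the image of $\mathcal M_N(R)$ becomes dense in $\mathcal X(R)$. The space $\mathcal X$ is convex and contains the uniform measure on the unit sphere, whose fourth moment is $1<R$. So the measures with fourth moment strictly less than $R$ are dense in $\mathcal X(R)$. The approximations in Step 1 of Section 5b can be made to converge in fourth moment, so they lie in $\mathcal M_N(R)$ when $N$ is large.

By compactness of $\mathcal X(R)$, the map $m\mapsto\mu_m$ is therefore an $\varepsilon_N$-isometry from $\mathcal M_N(R)$ to $\mathcal X(R)$, with $\varepsilon_N\to0$. ∎

## References

[AGS] L. Ambrosio, N. Gigli and G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser 2008.

[AH] M. F. Atiyah and N. J. Hitchin, *The Geometry and Dynamics of Magnetic Monopoles*, Princeton University Press 1988.

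[BB] J.-D. Benamou and Y. Brenier, *A computational fluid mechanics solution to the Monge–Kantorovich mass transfer problem*, Numer. Math. **84** (2000) 375–393.

[Bi1] R. Bielawski, *Monopoles and the Gibbons–Manton metric*, Commun. Math. Phys. **194** (1998) 297–321.

[Bi2] R. Bielawski, *Asymptotic metrics for SU(N)-monopoles with maximal symmetry breaking*, Commun. Math. Phys. **199** (1998) 297–325.

[Bo] S. Bolognesi, *Multi-monopoles and magnetic bags*, Nucl. Phys. **B752** (2006) 93–123.

[D1] S. K. Donaldson, *Nahm's equations and the classification of monopoles*, Commun. Math. Phys. **96** (1984) 387–407.

[D2] S. K. Donaldson, *Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles*, Proc. London Math. Soc. **50** (1985) 1–26.

[FKS] K. Fritzsch, C. Kottke and M. Singer, *Monopoles and the Sen conjecture: Part I*, arXiv:1811.00601.

[GM] G. W. Gibbons and N. S. Manton, *The moduli space metric for well-separated BPS monopoles*, Phys. Lett. **B356** (1995) 32–38.

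[Ha] D. Harland, *The large N limit of the Nahm transform*, arXiv:1102.3048.

[HPS] D. Harland, S. Palmer and C. Sämann, *Magnetic domains*, arXiv:1204.6685.

[Hu] J. Hurtubise, *Monopoles and rational maps: a note on a theorem of Donaldson*, Commun. Math. Phys. **100** (1985) 191–196.

[J] S. Jarvis, *Construction of Euclidean monopoles*, Proc. London Math. Soc. **77** (1998) 193–214.

[JT] A. Jaffe and C. H. Taubes, *Vortices and Monopoles*, Birkhäuser 1980.

[KS] C. Kottke and M. Singer, *Partial compactification of monopoles and metric asymptotics*, arXiv:1512.02979.

[L] M. Ledoux, *The Concentration of Measure Phenomenon*, American Mathematical Society 2001.

[LW] K.-M. Lee and E. J. Weinberg, *BPS magnetic monopole bags*, Phys. Rev. **D79** (2009) 025013.

[LY] P. Li and S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. **156** (1986) 153–201.

[M1] N. S. Manton, *A remark on the scattering of BPS monopoles*, Phys. Lett. **B110** (1982) 54–56.

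[M2] N. S. Manton, *Monopole planets and galaxies*, arXiv:1111.2934.

[N] H. Nakajima, *Monopoles and Nahm's equations*, in Einstein Metrics and Yang–Mills Connections, Marcel Dekker 1993.

[S] C. T. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. **1** (1988) 867–918.

[SW] W. Sun and W. Wang, *Bolognesi's conjecture for nonnegative-charge iterated magnetic bags*, arXiv:2611.34557.

[T] C. H. Taubes, *Magnetic bag like solutions to the SU(2) monopole equations on $\mathbb R^3$*, arXiv:1302.5314.

[U] K. Uhlenbeck, *Removable singularities in Yang–Mills fields*, Commun. Math. Phys. **83** (1982) 11–29.
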